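\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\def\n{\noindent}
\def\C{\mathbb C}
\def\cP{\mathcal P}
\def\cK{\mathcal K}
\def\cZ{\mathcal Z}
\def\vol{\mathop{\rm vol}}
\def\sk{\vskip5pt\noindent}
\def\eop{\hfill$\square$}

\begin{document}

\centerline{\bf Semicontinuity at the log canonical threshold}
\vskip1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract:} We prove the limiting case of the Demailly--Koll\'ar semicontinuity theorem for holomorphic maps. If the sets $\{|f|<r\}$ have volume of order $r^{2c}|\log r|^{m-1}$, then the same upper bound holds, with a single constant, for all holomorphic maps uniformly close to $f$. There is no loss in the exponent or in the power of the logarithm, and no restriction on the dimension or on the singularities. This answers the complex version of Arnold's question on uniform estimates for volumes.

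\section{Introduction and main results}

Consider a holomorphic map $f:\Omega\to\C^p$, not identically zero, on a domain $\Omega\subset\C^n$. Its log canonical threshold at $z\in\Omega$ is
$$c_z(f)=\sup\big\{c>0:\ |f|^{-2c}\hbox{ is integrable near }z\big\}.$$
When $f(z)=0$, resolution of singularities gives an integer $m_z(f)\in[1,n]$, the {\it multiplicity} of the threshold, such that for every small neighborhood $U$ of $z$
\begin{equation}\label{ind}
\vol\big(U\cap\{|f|<r\}\big)\asymp r^{2c_z(f)}|\log r|^{m_z(f)-1},\qquad 0<r\le\tfrac12 .
\end{equation}
Here $\asymp$ means that the ratio lies between two positive constants. If $K\subset\Omega$ is a compact set containing a zero of $f$, we let $c_K(f)$ be the minimum of $c_z(f)$ on $K$, and $m_K(f)$ the largest multiplicity at a point of $K$ where this minimum is reached. The following question goes back to Arnold \cite{Ar73}, who raised it for oscillatory integrals.
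\sk
{\bf Question.} {\it Does the upper bound in {\rm(\ref{ind})} hold uniformly for all small perturbations of $f$?}
\sk
For real analytic functions, the answer is yes in two variables, by theorems of Karpushkin (\cite{Ka86}, \cite{Ka98}), and no in three or more, by an example of Varchenko \cite{Va76}.

In the complex domain, stability {\it below} the threshold is well understood. It was proved in all dimensions by Demailly and Koll\'ar \cite{DK01}; see also Phong and Sturm \cite{PS00}. After the solution of the openness conjectures by Berndtsson \cite{Be13} and by Guan and Zhou \cite{GZ15}, Hiep \cite{Hi14} gave a short proof together with a weighted version. Darvas and Zhang \cite{DZ26} recently treated klt pairs. These theorems give a bound $C_\epsilon r^{2c_K(f)-\epsilon}$ on a neighborhood of $f$ which depends on $\epsilon$. Combined with the ascending chain condition of de Fernex, Ein and Musta\c t\u a \cite{FEM10}, they also give $c_K(g)\ge c_K(f)$ for $g$ near $f$. This says nothing about the multiplicity, or about the constant in the volume estimate for $g$. We show that the Question has a positive answer in every dimension.
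\sk
{\bf Main theorem.} {\it Let $f$ and $K$ be as above, and put $c=c_K(f)$, $m=m_K(f)$. There are a neighborhood $\Omega'\Subset\Omega$ of $K$ and constants $\delta,C>0$ such that every holomorphic map $g:\Omega\to\C^p$ with $\sup_\Omega|g-f|<\delta$ has the following properties.}
\vskip2pt\n
(i) (``Uniform volume estimate'') {\it For $0<r\le\frac12$,}
$$\vol\big(\Omega'\cap\{|g|<r\}\big)\le C\,r^{2c}\,|\log r|^{m-1}.$$
(ii) (``Domination'') {\it For every nonincreasing function $\chi:[0,+\infty)\to[0,+\infty]$,}
$$\int_{\Omega'}\chi(|g|)\,d\lambda\le C\int_\Omega\chi(|f|)\,d\lambda ,$$
{\it where $d\lambda$ is the Lebesgue measure.}
\sk
In the corollaries, $c$, $m$, $\Omega'$ and $\delta$ are those of the theorem.
\sk
{\bf Corollary 1.1} (``Semicontinuity of the multiplicity''). {\it If $\sup_\Omega|g-f|<\delta$ and $z\in\Omega'$, then either $c_z(g)>c$, or $c_z(g)=c$ and $m_z(g)\le m$.}
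\sk
{\bf Corollary 1.2} (``Stability of critical integrals''). {\it Let $\alpha>m$. As $g$ tends uniformly to $f$, the function $|g|^{-2c}\log^{-\alpha}(e+1/|g|)$ tends to $|f|^{-2c}\log^{-\alpha}(e+1/|f|)$ in $L^1(\Omega')$.}
\sk
{\bf Corollary 1.3} (``A compact family has a worst member''). {\it Let $\mathcal F$ be a set of holomorphic maps $\Omega\to\C^p$ which is compact for locally uniform convergence and does not contain the zero map. Assume that some member vanishes at a point of $K$. Then there are $f_0\in\mathcal F$ and $C>0$ such that}
$$\vol\big(K\cap\{|g|<r\}\big)\le C\vol\big(\Omega\cap\{|f_0|<r\}\big)\qquad\hbox{\it for all }g\in\mathcal F,\ r>0 .$$

\n
Cor.~1.1 follows by comparing (i) with (\ref{ind}) for $g$. In Cor.~1.2, assertion (i) bounds the integral over $\Omega'\cap\{|g|<r\}$ by $C|\log r|^{m-\alpha}$, so the functions are uniformly integrable; they also converge almost everywhere. For Cor.~1.3, apply (i) on a relatively compact subdomain containing $K$, and cover $\mathcal F$ by finitely many of the resulting neighborhoods. (Near a map without zeros on $K$ there is nothing to prove.) Then take for $f_0$ the centre whose bound is largest as $r\to0$.
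\sk
{\bf Remark 1.4.} Unlike the Demailly--Koll\'ar theorem, (i) does not extend to plurisubharmonic perturbations of $\log|f|$, since $(1+\epsilon)\log|f|$ has a smaller threshold. Nor can one insert a fixed holomorphic weight $|F|^2$ and use the weighted threshold; see \cite[Remark 1.3]{Hi14}.
\sk
{\bf Remark 1.5.} The perturbations do not reduce to a family with finitely many parameters. For instance, $z_1^2-h(z_2)$ can have arbitrarily many singular points while $h$ is arbitrarily small. We first treat polynomials of bounded degree. For these we show that the volumes at all very small levels are controlled by the behavior at one level, a fixed power of the distance to the set of more singular polynomials (Lemma 2.4). This allows us to make $g$ polynomial in one variable after another, by Weierstrass division.

Some ingredients come from earlier work. Truncation is central in \cite{Ko08} and \cite{FEM10}, and Weierstrass preparation is used for stability problems in \cite{PS00}. Lemma 2.1 is the inversion of adjunction argument of \cite{DK01}, with the multiplicity kept track of. Lemma 2.2 reflects a known property of minimal log canonical centres \cite[Chapter 4]{Ko13}. Our proof of it adapts the choice, made in \cite{Hi14}, of a slice close to the origin but not through it.

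\section{Proof of the main theorem}

We fix $c>0$. The letter $C$ denotes constants that may change from line to line. We first recall the tools.
\sk
{\bf Extension theorem} (\cite{OT87}, in the form of \cite{Oh88}). {\it Let $\Omega$ be a pseudoconvex domain, $\varphi$ a plurisubharmonic function on $\Omega$, and $s$ a holomorphic function with $ds\ne0$ on $H=\{s=0\}$. If the right hand side below is finite, there is a holomorphic function $G$ on $\Omega$, equal to $1$ on $H$, such that
$$\int_\Omega\frac{|G|^2e^{-\varphi}}{(1+|s|^2)^{3/2}}\,d\lambda\le C\int_H\frac{e^{-\varphi}}{|ds|^2}\,d\lambda_H ,$$
where $C$ depends only on the dimension.}
\sk
{\bf Semicontinuity below the threshold} (\cite{DK01}, \cite{Be13}; see \cite[Main theorem (i)]{Hi14}). {\it If $\varphi$ is plurisubharmonic with $e^{-2\varphi}$ integrable, and plurisubharmonic functions $\psi_j$ tend to $\varphi$ in $L^1_{\rm loc}$, then $e^{-2\psi_j}\to e^{-2\varphi}$ in $L^1_{\rm loc}$.}
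\sk
{\bf Weierstrass division with parameters.} Let $J(w',w_d)$ be holomorphic near $0$ with $J(0,w_d)\not\equiv0$. On a fixed small polydisc, every $J'$ close to $J$ factors as $uR$, where $u$ is a unit and $R$ is monic of fixed degree $k$ in $w_d$. Given $M\ge1$, every holomorphic $g$ can be written $g=R^Mh+\tilde g$ with $\tilde g$ polynomial of degree $<kM$ in $w_d$. By the Cauchy formulas, $R$, $u^{\pm1}$, $h$ and $\tilde g$ depend continuously on $(J',g)$ in the uniform norm, on a slightly smaller polydisc.
\sk
{\bf Log resolutions.} Let $\nu$ be a log resolution of the ideal generated by the components of $f$. Every point upstairs is the centre of a polydisc chart in which $|f\circ\nu|\asymp|y^\alpha|$ and $|{\rm Jac}\,\nu|\asymp|y^\kappa|$. We call $y_i$ {\it critical} if $\kappa_i+1=c\alpha_i$. Suppose $\alpha\ne0$, and that $c'=\min_i(\kappa_i+1)/\alpha_i$ is reached for exactly $\mu'$ indices. Polar coordinates give, for large $t$,
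\begin{equation}\label{model}
\int_{\{|y^\alpha|<e^{-t}\}}|y^\kappa|^2\,d\lambda(y)\asymp e^{-2c't}\,t^{\mu'-1}.
\end{equation}

We set $\mu_z(f)=0$ if $c_z(f)>c$, and $\mu_z(f)=m_z(f)$ if $c_z(f)=c$. We set $\mu_z(f)=\infty$ if $c_z(f)<c$ or $f\equiv0$. When finite, $\mu_z(f)$ is the largest number of critical coordinates in a chart centred above $z$. For an integer $\mu\ge0$, we have $\mu_z(f)\le\mu$ if and only if
$$\int_U|f|^{-2(c-\epsilon)}d\lambda=O(\epsilon^{-\mu})\qquad(\epsilon\searrow0)$$
on some neighborhood $U$ of $z$. In particular $\mu_z(f)$ is upper semicontinuous in $z$.

Now let $f(x,w)=f_w(x)$ depend on two groups of variables. Apply Sard's theorem to the projection to $w$ of all strata of a log resolution. For almost every $w$, the fibre is then a log resolution of $f_w$ with the same exponents. Hence
\begin{equation}\label{sard}
\hbox{for almost every $w$,}\qquad\mu_x(f_w)=\mu_{(x,w)}(f)\quad\hbox{for all }x .
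\end{equation}

\n
{\bf Lemma 2.1.} {\it If $H$ is an affine hyperplane through $z$, then $\mu_z(f)\le\mu_z(f|_H)$.}
\sk
{\it Proof.} Assume that $\mu=\mu_z(f|_H)$ is finite. On a small ball $U$ centred at $z$, the extension theorem gives $G_\epsilon$ with $G_\epsilon(z)=1$ and
$$\int_U|G_\epsilon|^2|f|^{-2(c-\epsilon)}d\lambda\le C\epsilon^{-\mu}.$$
In a small chart centred above $z$, the pull-back of $|f|^{-2(c-\epsilon)}d\lambda$ is comparable, uniformly in $\epsilon$, to a measure invariant under rotation of each coordinate. By the mean value inequality for $|G_\epsilon\circ\nu|^2$, the chart has mass at most $C\epsilon^{-\mu}$. Finitely many such charts cover the inverse image of a neighborhood of $z$.\eop
\sk
{\bf Lemma 2.2.} {\it Let $\mu_0(f)\le m$ with $m\ge1$, and let $J$ be holomorphic near $0$. Assume that there are points $z_j\to0$ with $\mu_{z_j}(f)=m$ and $J(z_j)\ne0$. Then there are $\sigma>0$ and a neighborhood of $0$ on which $|f|^{-2(c-\eta)}|J|^{-2\sigma}$ is integrable for every $\eta\in(0,c)$.}
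\sk
{\it Proof.} We may assume $J(0)=0$. Take a log resolution $\nu$ which also makes $J$ monomial. It is enough to show that no critical coordinate of a chart centred above $0$ divides $J\circ\nu$. Suppose that one does. Then there is $\theta>0$ such that
$$e^{-\varphi_\epsilon}:=|f|^{-2(c-\epsilon)}|J|^{-2\theta\epsilon}$$
is not integrable near $0$ for any small $\epsilon>0$. Fix a ball $U$ centred at $0$ on which $|J|\le1$ and $\int_U|f|^{-2(c-\epsilon)}d\lambda\le C\epsilon^{-m}$.

Above $z_j$ there is a point lying on $m$ critical divisors. A subsequence of these points converges to a point $q$ above $0$. So, in a chart centred at $q$, there are critical coordinates $y_1,\dots,y_m$ such that $J\circ\nu\not\equiv0$ on $S=\{y_1=\dots=y_m=0\}$. Choose a small closed disc $\gamma\subset S$ centred at $q$, with $J\circ\nu\ne0$ on $\partial\gamma$.

Let $G$ be holomorphic on $U$. The mean value inequality in $y_1,\dots,y_m$ bounds $\epsilon^{-m}\int_S|G\circ\nu|^2|y''^{\,\kappa''}|^2d\lambda_S$ by $C\int_U|G|^2e^{-\varphi_\epsilon}d\lambda$, where $y''$ denotes the other coordinates. An $L^2$ norm with a fixed monomial weight controls a holomorphic function on compact sets. Thus
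\begin{equation}\label{disc}
\sup_\gamma|G\circ\nu|^2\le C\epsilon^m\int_U|G|^2e^{-\varphi_\epsilon}d\lambda .
\end{equation}

Let $k$ be a large integer, and take $\epsilon$ so small that $2^{4k\theta\epsilon}\le2$. One of the $k$ sets $\{2^{-i-1}<|J|\le2^{-i}\}$, $k\le i<2k$, has mass at most $Ck^{-1}\epsilon^{-m}$ for the measure $|f|^{-2(c-\epsilon)}d\lambda$ on $U$. By the coarea formula there is a regular value $\tau$ of $J$ with $2^{-2k}\le|\tau|\le2^{-k}$ and
$$\int_{U\cap\{J=\tau\}}\frac{e^{-\varphi_\epsilon}}{|dJ|^2}\le\frac{C}{k\,|\tau|^2\epsilon^m}.$$
The extension theorem with $s=J-\tau$ gives $G=1+(J-\tau)h$, with $h$ holomorphic, such that $\int_U|G|^2e^{-\varphi_\epsilon}d\lambda$ satisfies the same bound. By (\ref{disc}), $|G\circ\nu|\le Ck^{-1/2}|\tau|^{-1}$ on $\gamma$. For large $k$, the function $|J\circ\nu-\tau|$ is bounded below on $\partial\gamma$ by a fixed positive number. The maximum principle for $h\circ\nu$ on $\gamma$ therefore yields
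$$|G(0)-1|=|\tau|\,|h(0)|\le C\big(2^{-k}+k^{-1/2}\big).$$
Here $C$ is independent of $k$ and $\epsilon$. So $G(0)\ne0$ for large $k$, and $e^{-\varphi_\epsilon}$ is integrable near $0$. This is a contradiction.\eop
\sk
{\bf Families of polynomials.} Let $\cP$ be the space of polynomial maps $\C^\ell\to\C^p$ of degree at most $D$, with a fixed norm. Here $\ell\ge1$.
\sk
{\bf Lemma 2.3.} {\it For every integer $\mu\ge0$, the set $\cZ_\mu=\{(x,P):\mu_x(P)>\mu\}$ is a closed algebraic subset of $\C^\ell\times\cP$.}
\sk
{\it Proof.} Let $B\ne\{0\}$ be an irreducible algebraic subset of $\cP$. Take a log resolution of the map $(x,P)\mapsto P(x)$ on $\C^\ell\times B_{\rm reg}$. Over a dense Zariski open subset of $B$ it restricts to a log resolution of each $P$, and there $\cZ_\mu$ is the image of a union of strata. By Noetherian induction, $\cZ_\mu$ is constructible.

A point $(x_0,P_0)$ of its Zariski closure is therefore the centre of a holomorphic disc $\zeta\mapsto(x_\zeta,P_\zeta)$ which lies in $\cZ_\mu$ for $\zeta\ne0$. Put $F(x,\zeta)=P_\zeta(x_\zeta+x)$. If $\mu_{x_0}(P_0)\le\mu$, Lemma 2.1 gives $\mu_{(0,\zeta)}(F)\le\mu$ for small $\zeta$. By (\ref{sard}), $\mu_{x_\zeta}(P_\zeta)\le\mu$ for almost every small $\zeta$, which is absurd.\eop
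\sk
{\bf Weak toroidalization} (\cite{AK00}, \cite[Theorem 1.1]{ADK13}). {\it Let $X\to B$ be a dominant morphism of complex algebraic varieties and $E\subsetneq X$ a closed subset. There are modifications $X'\to X$ and $\pi:B'\to B$, with $X'$ and $B'$ smooth, simple normal crossing divisors $E_X\subset X'$ and $E_B\subset B'$, and a toroidal morphism $\phi:(X',E_X)\to(B',E_B)$ lying over $X\to B$. Moreover $E_X$ contains the inverse image of $E$, and $X'\setminus E_X\to X$ is an open embedding.}
\sk
That $\phi$ is toroidal means the following. Near each point of $X'$ and its image there are holomorphic coordinates $(y,v)$ and $b$ such that
$$E_X=\{y_1\cdots y_h\,v_1\cdots v_e=0\},\qquad E_B=\{b_1\cdots b_j=0\},\qquad b_k\circ\phi=v^{\gamma_k}\ \hbox{ for all }k .$$
The integer vectors $\gamma_k$ are linearly independent, and each of $v_1,\dots,v_e$ divides $(b_1\cdots b_j)\circ\phi$. At the given points, the coordinates appearing in $E_X$ and $E_B$ vanish, and the remaining $v_i$ and $b_k$ equal $1$.

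For a bounded open set $U$ we put
$$V(P,U,t)=e^{2ct}\vol\big(U\cap\{|P|<e^{-t}\}\big),\qquad T(P,U,t)=\int_U\max(|P|,e^{-t})^{-2c}\,d\lambda .$$
The function $T$ increases with $t$. For $t\ge0$ we have $V\le T$ and
\begin{equation}\label{VT}
2c\int_0^tV(P,U,\tau)\,d\tau\le T(P,U,t)\le\vol U+2c\int_0^tV(P,U,\tau)\,d\tau .
\end{equation}
Also, $T$ is insensitive to perturbations of size $e^{-t}$:
\begin{equation}\label{stab}
\sup_U|P-P'|\le Ae^{-t}\quad\Longrightarrow\quad T(P',U,t)\le(1+A)^{2c}\,T(P,U,t).
\end{equation}
Given a polydisc $U\subset\C^\ell$, we call a pair $(P,L)$ {\it $\mu$-admissible} if $L\ge1$ and $\mu_x(P')\le\mu$ for all $x\in U$ and all $P'\in\cP$ with $\|P'-P\|<e^{-L}$. The next lemma is the main step.
\sk
{\bf Lemma 2.4.} {\it Let $U'\Subset U$ be polydiscs, $\cK\subset\cP$ a compact set, and $\mu\ge0$ an integer. There are $C,N\ge1$ such that, for every $\mu$-admissible pair $(P,L)$ with $P\in\cK$,}
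\begin{equation}\label{key}
V(P,U',t)\le C\,t^{\mu-1}L^{-\mu}\,T(P,U,NL)\qquad\hbox{\it for all }t\ge2NL .
\end{equation}
{\it Proof.} The estimate remains true when $N$ is increased. We fix $U$ and $\mu$, and prove it for $P$ in an irreducible algebraic subset $B\subset\cP$, for all $U'$ and $\cK$, by induction on $\dim B$. Since $(0,L)$ is never admissible, we may assume $B\ne\{0\}$.

Let $X$ be the blow-up of $\C^\ell\times B$ along the ideal generated by the components of $P(x)$, and let $E\subset X$ be the zero set of this ideal. We apply weak toroidalization to $X\to B$, and write $\xi:X'\to\C^\ell$ for the projection. The map $(\xi,\phi):X'\to\C^\ell\times B'$ is proper, and it is an open embedding outside $E_X$. For $b\notin E_B$, the map $\xi:X'_b\to\C^\ell$ on the fibre of $\phi$ is a log resolution of $\pi(b)$. The induction hypothesis applies to the components of $\pi(E_B)$. So we only need to consider $P=\pi(b)$ with $b\notin E_B$.

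Choose polydiscs $U'\Subset U_1\Subset U_2\Subset U$. Cover the compact set $(\xi,\phi)^{-1}(\overline{U'}\times\pi^{-1}(\cK))$ by finitely many polydiscs $Q$ in toroidal coordinates. We take each $Q$ relatively compact in a chart $\hat Q$ with $\xi(\hat Q)\subset U_1$, and $\phi(\hat Q)$ relatively compact in a small coordinate polydisc of $B'$. On $\hat Q$,
\begin{equation}\label{mono}
|P\circ\xi|\asymp|y^\alpha v^\beta|,\qquad\xi^*d\lambda\,|_{X'_b}\asymp|y^\kappa v^{\beta'}|^2\,d\lambda(y)\,d\omega_b(v),
\end{equation}
uniformly in $b$. Here $\omega_b$ is the measure on the fibre of $v\mapsto b$ defined by the quotient of the forms $\bigwedge dv_i/v_i$ and $\bigwedge db_k/b_k$. Indeed, the ideal of $P$ is invertible on $X'$, and both this ideal and the Jacobian of $(\xi,\phi)$ are trivial outside $E_X$.

It is enough to prove (\ref{key}) for each of the quantities
$$V_Q(t)=e^{2ct}\vol\big(\xi(Q\cap X'_b)\cap\{|P|<e^{-t}\}\big).$$
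We fix $Q$ and $b$ with $Q\cap X'_b\ne\emptyset$. We put $\Lambda=1+\max_{k\le j}\log(1/|b_k|)$, and $\Lambda=1$ if $j=0$.
\sk
{\bf Step 1}: {\it there is $N_1\ge1$, depending only on the chart, such that}
\begin{equation}\label{late}
V_Q(t)\le C\,(t/t_0)^{\mu-1}\,V_Q(t_0)\qquad\hbox{\it for }t\ge t_0\ge N_1\Lambda .
\end{equation}
Each of $v_1,\dots,v_e$ divides some $b_k$ with $k\le j$, so $|v^\beta|\ge e^{-C\Lambda}$ on $Q\cap X'_b$. If $\alpha=0$, then $V_Q(t)=0$ for $t\ge N_1\Lambda$ with $N_1$ large. Otherwise we integrate first in $y$, using (\ref{model}). For $t\ge N_1\Lambda$ we have $t+\log|v^\beta|\asymp t$, and we obtain
$$V_Q(t)\asymp M(b)\,e^{-2(c'-c)t}\,t^{\mu'-1},\qquad M(b)=\int|v^\beta|^{-2c'}|v^{\beta'}|^2\,d\omega_b .$$
Since $\phi$ does not depend on $y$, the set $Q\cap X'_b$ contains a point with $y=0$. It lies above some $x\in U$, and $\mu_x(P)\le\mu$. Hence either $c'>c$, or $c'=c$ and $\mu'\le\mu$. Both alternatives give (\ref{late}).
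\sk
{\bf Step 2}: {\it there are $N_0\ge1$ and $N_2\ge8N_0$ such that, if $\Lambda>N_2L$, then}
\begin{equation}\label{early}
V_Q(t)\le C\,t^{\mu-1}L^{-\mu}\,T(P,U,4N_0L)\qquad\hbox{\it for }8N_0L\le t\le N_1\Lambda .
\end{equation}
As $\Lambda>1$, we may number the coordinates so that $\rho:=|b_1|=e^{1-\Lambda}$. Put $P_\zeta=\pi(\zeta,b_2,\dots)$, for $\zeta$ in a disc $|\zeta|<r_0$ which depends only on the chart. Then $P=P_{b_1}$, while $P_0$ lies in a fixed compact subset of $\pi(E_B)$. Let $N_0$ be the constant given by the induction hypothesis for this compact set and the polydisc $U_2$. Write $\mathcal T=T(P,U,4N_0L)$.

If $N_2$ is large, then $\|P_0-P\|\le C\rho\le e^{-4N_0L}$. So $(P_0,2L)$ is admissible, and $T(P_0,U,4N_0L)\le C\mathcal T$ by (\ref{stab}). The induction hypothesis gives
\begin{equation}\label{hyp}
V(P_0,U_2,\tau)\le C\,\tau^{\mu-1}L^{-\mu}\,\mathcal T\qquad(\tau\ge4N_0L).
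\end{equation}
Let $\epsilon=\min(c/2,\,1/(8N_1))$, and consider on $\Omega_2=U_2\times\{|\zeta|<r_0\}$ the weight
$$\varphi(x,\zeta)=2c\log|P_\zeta(x)|+2\epsilon\,\big|\,t+\log|P_\zeta(x)|\,\big| .$$
It is a convex increasing function of $\log|P_\zeta(x)|$, hence plurisubharmonic, and $\varphi\le C+2\epsilon t$.

We estimate $W=\int_{U_2}e^{-\varphi(x,0)}d\lambda$. The set $\{|P_0|\ge e^{-4N_0L}\}$ contributes at most $Ce^{-\epsilon t}\mathcal T$, because $t\ge8N_0L$. For $\tau\in4N_0L+\mathbb N$, the set $\{e^{-\tau-1}\le|P_0|<e^{-\tau}\}$ contributes at most $Ce^{-2\epsilon|t-\tau|}V(P_0,U_2,\tau)$. We sum with the help of (\ref{hyp}), and use $e^{-\epsilon t}\le C/t\le Ct^{\mu-1}L^{-\mu}$. This gives
\begin{equation}\label{W}
W\le C\,t^{\mu-1}L^{-\mu}\,\mathcal T .
\end{equation}

The extension theorem with $s=\zeta/\rho$ gives a holomorphic function $G$ on $\Omega_2$ with $G(x,0)=1$ and
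\begin{equation}\label{ext}
\int_{\Omega_2}\frac{|G|^2e^{-\varphi}}{(1+|\zeta|^2/\rho^2)^{3/2}}\,d\lambda\le C\rho^2W .
\end{equation}
In particular $\int_{\Omega_2}|G|^2d\lambda\le C\rho^{-1}e^{2\epsilon t}W$. We have $\mathcal T\le Ce^{8cN_0L}$, $t\le N_1\Lambda$ and $L<\Lambda/N_2$. So the Cauchy estimates give, for $x\in U_1$ and $|\zeta|\le2\rho$,
$$|G-1|^2\le C\rho\,e^{2\epsilon t}W\le C\Lambda^\mu\exp\Big(-\Lambda+\frac\Lambda4+\frac{8cN_0}{N_2}\Lambda\Big).$$
The constant is independent of $N_2$, and $\Lambda>N_2$. We fix $N_2$ so large that the right hand side is at most $\frac14$. For any constant $C_0\ge0$, we have $e^{-\varphi}\ge C^{-1}e^{2ct}$ where $|P_\zeta|<e^{-t+C_0}$. Thus (\ref{ext}) implies
\begin{equation}\label{avg}
\int_{\{|\zeta|\le2\rho\}}V(P_\zeta,U_1,t-C_0)\,d\lambda(\zeta)\le C\rho^2W .
\end{equation}

It remains to pass from this average to the value $\zeta=b_1$. Choose a vector $a$ with $\gamma_1\cdot a=1$ and $\gamma_k\cdot a=0$ for $k\ge2$. For complex $\theta$ in a fixed small disc, the map
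$$(y,v)\longmapsto\big(y,(e^{\theta a_i}v_i)_i\big)$$
sends $Q\cap X'_b$ into the part of $\hat Q$ lying above $(e^\theta b_1,b_2,\dots)$. It preserves the measures $d\lambda(y)\,d\omega_b(v)$, and it multiplies the monomials in (\ref{mono}) by factors bounded above and below. Hence, for a suitable constant $C_0$,
$$V_Q(t)\le C\,V(P_\zeta,U_1,t-C_0),\qquad\zeta=e^\theta b_1 .$$
These values of $\zeta$ fill a subset of $\{|\zeta|\le2\rho\}$ of area at least $C^{-1}\rho^2$. So (\ref{avg}) gives $V_Q(t)\le CW$, and (\ref{early}) follows from (\ref{W}).
\sk
{\bf Step 3}: {\it conclusion.} Take $N\ge\max(4N_0,2N_1N_2)$ and $t\ge2NL$. If $\Lambda\le N_2L$, then (\ref{late}) applies to every $t_0\in[NL/2,NL]$. We average over $t_0$ and use (\ref{VT}) to obtain (\ref{key}) for $V_Q$.

If $\Lambda>N_2L$ and $t\le N_1\Lambda$, we use (\ref{early}). If $\Lambda>N_2L$ and $t>N_1\Lambda$, we use (\ref{late}) with $t_0=N_1\Lambda$, followed by (\ref{early}) at $t_0$.\eop
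\sk
From now on $m\ge1$ is a fixed integer. We say that a map $g$ satisfies (E) on an open set $\Omega'$ if
$$\vol\big(\Omega'\cap\{|g|<e^{-t}\}\big)\le C\,e^{-2ct}\,t^{m-1}\qquad\hbox{for all }t\ge1 .\eqno{\rm(E)}$$
It holds near $z$ if and only if $\mu_z(g)\le m$. A family satisfies (E) {\it uniformly} if $\Omega'$ and $C$ are the same for all its members. Lemma 2.3, and Lemma 2.4 with a constant $L$, settle the case of polynomials:
\begin{equation}\label{poly}
\hbox{\it if $\mu_x(P)\le m$, then {\rm(E)} holds uniformly near $x$ for all $P'\in\cP$ close to $P$.}
\end{equation}

We identify a holomorphic map $w\mapsto g_w$ with values in $\cP$ with the map $g(x,w)=g_w(x)$.
\sk
{\bf Lemma 2.5.} {\it Let $U'$, $U$, $\cK$, $N$ be as in Lemma 2.4, with $\mu=m-1$. Let $\Delta\subset\C^d$ be a polydisc, $g:\Delta\to\cK$ and $\tilde g:\Delta\to\cP$ holomorphic maps, and $L:\Delta\to[1,+\infty]$ a measurable function. Assume that $(g_w,L(w))$ is $(m-1)$-admissible whenever $L(w)$ is finite, and that
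$$\|g_w-\tilde g_w\|\le A\,e^{-2NL(w)}\qquad(w\in\Delta).$$
If $\tilde g$ satisfies {\rm(E)} on $U\times\Delta$, then $g$ satisfies {\rm(E)} on $U'\times\Delta$. The constant depends on $g$, $\tilde g$, $L$ only through $A$ and the constant for $\tilde g$.}
\sk
{\it Proof.} Fix $t\ge1$. Over the set where $2NL(w)>t$ we have $|g-\tilde g|\le Ce^{-t}$, and the required bound follows from (E) for $\tilde g$.

The rest of $\Delta$ is the union of sets $\Delta_i$, with $1\le2^i\le t$, on which $2^i\le NL(w)<2^{i+1}$. For $w\in\Delta_i$, Lemma 2.4 and (\ref{stab}) give
$$V(g_w,U',t)\le C\,t^{m-2}\,2^{-i(m-1)}\,T(\tilde g_w,U,2^{i+1}).$$
By (\ref{VT}) and (E) for $\tilde g$, we have $\int_\Delta T(\tilde g_w,U,2^{i+1})\,d\lambda(w)\le C2^{im}$. Therefore
$$\sum_i\int_{\Delta_i}V(g_w,U',t)\,d\lambda(w)\le C\,t^{m-2}\sum_{2^i\le t}2^i\le C\,t^{m-1}.\eqno\square$$

\n
{\bf Lemma 2.6.} {\it Let $\Delta$ be a neighborhood of $0$ in $\C^d$ and $f:\Delta\to\cP$ a holomorphic map. Assume that}
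\vskip2pt\n
(a) $\mu_0(f)\le m$;
\vskip2pt\n
(b) {\it $\mu_x(f_0)\le m-1$ for all $x\ne0$ near $0$.}
\vskip2pt\n
{\it Then {\rm(E)} holds uniformly near $0\in\C^\ell\times\C^d$ for all holomorphic $g:\Delta\to\cP$ uniformly close to $f$.}
\sk
{\it Proof.} We use induction on $d$, for all $\ell$ and $D$ at once. The case $d=0$ is (\ref{poly}). Let $d\ge1$. If $\mu_0(f_0)\le m$, we apply (\ref{poly}) to each $g_w$ and integrate in $w$. So we assume $\mu_0(f_0)>m$.

Choose a polydisc $U$ centred at $0$ such that (b) holds on $\overline U\setminus\{0\}$ and $\mu_z(f)\le m$ near $\overline U\times\{0\}$. By Lemma 2.3 there is a ball $\mathcal A\subset\cP$ centred at $f_0$ such that $\cZ_{m-1}$ does not meet $\partial U\times\mathcal A$. For $\mu\in\{m-1,m\}$, the projection of $\cZ_\mu\cap(U\times\mathcal A)$ to $\mathcal A$ is then proper. By Remmert's theorem its image $Z_\mu$ is analytic, and it contains $f_0$.

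After shrinking $\mathcal A$, each $Z_\mu$ is the common zero set of finitely many holomorphic functions $I$ that are bounded together with their derivatives. Let $\cK$ be the concentric closed ball of half the radius. Multiplying $I$ by a small constant, we may assume that for $P\in\cK$
\begin{equation}\label{I}
|I(P)|\le1/e,\qquad\{P':\|P'-P\|<2|I(P)|\}\subset\mathcal A\setminus Z_\mu .
\end{equation}
Once $I$ is chosen, we put
$$J_g(w)=I(g_w),\qquad L_g(w)=-\log|J_g(w)| ,$$
for $g$ close to $f$ and $w$ close to $0$. The pair $(g_w,L_g(w))$ is $\mu$-admissible whenever $J_g(w)\ne0$. We distinguish two cases.
\sk
{\bf Case 1}: {\it $f_w\notin Z_{m-1}$ for some $w$ arbitrarily close to $0$.} We take $\mu=m-1$ and choose $I$ such that the germ $J_f$ is not zero. Note that $J_f(0)=0$. Fix a polydisc $U'\Subset U$ centred at $0$, and an integer $N$ for which Lemma 2.4 holds.

After a linear change of the coordinates $w=(w',w_d)$, we have $J_f(0,w_d)\not\equiv0$. Write $J_g=u_gR_g$ by Weierstrass preparation, and divide the coefficients of $g$ by $R_g^{2N}$. The remainder $\tilde g$ takes its values in $\cP$, is polynomial of bounded degree in $(x,w_d)$, and tends to $\tilde f$ as $g$ tends to $f$. On a fixed neighborhood of $w=0$,
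\begin{equation}\label{rem}
\|g_w-\tilde g_w\|\le A\,|J_g(w)|^{2N}=A\,e^{-2NL_g(w)},
\end{equation}
with $A$ independent of $g$. In particular $\tilde f_0=f_0$.

We check that $\tilde f$ satisfies (a) and (b), with $(x,w_d)$ as the polynomial variables and $w'$ as the parameter. For small $w$ we have $\tilde f_w\in\cK$ and $\|f_w-\tilde f_w\|\le|J_f(w)|$. By (\ref{I}), the pair $(\tilde f_w,L_f(w))$ is $(m-1)$-admissible if $J_f(w)\ne0$. Also, $f$ satisfies (E) on $U\times\Delta_1$ for a small polydisc $\Delta_1$, by the choice of $U$. We apply Lemma 2.5 with $(\tilde f,f)$ in place of $(g,\tilde g)$. It shows that $\tilde f$ satisfies (E) near $0$, which is (a).

For (b), let $(x,w_d)\ne0$ be small, and put $w=(0,w_d)$. If $w_d\ne0$, then $J_f(w)\ne0$, so $\mu_x(\tilde f_w)\le m-1$ by admissibility. If $w_d=0$, then $x\ne0$, and the same inequality holds because $\tilde f_0=f_0$. Now Lemma 2.1, applied inside the space $\{w'=0\}$, gives (b).

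By the induction hypothesis, the maps $\tilde g$ satisfy (E) uniformly near $0$. They also do so near each point $(x,0)$ with $x\in\overline U\setminus\{0\}$, by (\ref{poly}) applied to the slices $\tilde g_w$, which are close to $f_0$. By compactness, they satisfy (E) uniformly on $U\times\Delta_2$ for some small polydisc $\Delta_2$. Then (\ref{rem}) and Lemma 2.5 show that the maps $g$ satisfy (E) uniformly on $U'\times\Delta_2$.
\sk
{\bf Case 2}: {\it $f_w\in Z_{m-1}$ for all $w$ near $0$.} By (\ref{sard}) and the choice of $U$, we have $f_w\notin Z_m$ for almost every small $w$. We take $\mu=m$ and choose $I$ such that the germ $J_f$ is not zero.

For almost every small $w$ we then have $J_f(w)\ne0$, and there is $x_w\in U$ with
$$\mu_{(x_w,w)}(f)=\mu_{x_w}(f_w)=m .$$
Since $\cZ_{m-1}$ is closed, (b) forces $x_w\to0$ as $w\to0$. Lemma 2.2 therefore gives $\sigma>0$ and a neighborhood $\Omega_1$ of $0$ on which $|f|^{-2(c-\eta)}|J_f|^{-2\sigma}$ is integrable for every $\eta\in(0,c)$.

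We shrink $U$, which preserves admissibility, and choose a polydisc $\Delta_1$ so that $U\times\Delta_1\Subset\Omega_1$. Take $U'\Subset U$ centred at $0$, and let $N$ be given by Lemma 2.4. If $J_g(w)\ne0$, then for all $t\ge1$
$$V(g_w,U',t)\le C\,t^{m-1}\,T\big(g_w,U,2NL_g(w)\big).$$
This follows from (\ref{key}) when $t\ge2NL_g(w)$, and from $V\le T$ otherwise. Put $\eta=\min(c/2,\sigma/(2N))$. Since $\max(|P|,e^{-s})^{-2c}\le e^{2\eta s}|P|^{-2(c-\eta)}$, we obtain
$$\int_{\Delta_1}V(g_w,U',t)\,d\lambda(w)\le C\,t^{m-1}\int_{U\times\Delta_1}|g|^{-2(c-\eta)}|J_g|^{-2\sigma}\,d\lambda .$$
As $g\to f$, the plurisubharmonic function $(c-\eta)\log|g|+\sigma\log|J_g|$ tends in $L^1_{\rm loc}$ to the corresponding function for $f$. By semicontinuity below the threshold, the last integral is bounded for $g$ close to $f$. This is (E).\eop
\sk
{\it Proof of the main theorem.} We take $c=c_K(f)$ and $m=m_K(f)$, so that $\mu_z(f)\le m$ for all $z\in K$.
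\sk
{\it Proof of statement {\rm(i)}.} By compactness, it is enough to prove that (E) holds uniformly near a given point of $K$, which we take to be $0$. This is clear if $f(0)\ne0$.

Otherwise, we renumber the components and choose coordinates $(x,w)\in\C\times\C^{n-1}$ so that $f_1(x,0)\not\equiv0$. For $g$ close to $f$, replace $g_1$ by its Weierstrass polynomial in $x$, and replace $g_2,\dots,g_p$ by their remainders modulo this polynomial. The resulting map $\hat g$ is polynomial of bounded degree in $x$, and it tends to $\hat f$ as $g\to f$. Moreover $|\hat g|\asymp|g|$ on a fixed neighborhood of $0$, uniformly in $g$.

We have $\mu_0(\hat f)=\mu_0(f)\le m$, and $\hat f(x,0)\ne0$ for small $x\ne0$. So Lemma 2.6 applies with $\ell=1$ and $d=n-1$. It gives (E) uniformly for the maps $\hat g$, hence for the maps $g$. This proves (i) for $r\le1/e$. The remaining values of $r$ only affect the constant.
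\sk
{\it Proof of statement {\rm(ii)}.} Apply the lower bound in (\ref{ind}) at a point of $K$ where $c$ and $m$ are both reached. Together with (i), and the fact that $\Omega'$ has finite volume, it gives
$$\vol\big(\Omega'\cap\{|g|\le r\}\big)\le C\vol\big(\Omega\cap\{|f|<r\}\big)\qquad\hbox{for all }r>0 .$$
By (i), the zero set of $g$ in $\Omega'$ has measure zero. For each $\tau\ge0$, the set $\{\chi>\tau\}$ is either empty or an interval starting at $0$. Hence
$$\vol\big(\Omega'\cap\{\chi(|g|)>\tau\}\big)\le C\vol\big(\Omega\cap\{\chi(|f|)>\tau\}\big),$$
and integration in $\tau$ yields (ii).\eop

\end{document}
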